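\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{dfn}{Definition}

\title{On periodic motions and decay of an inviscid gas in a closed tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional isentropic Euler equations, with any adiabatic exponent $\gamma>1$, for a gas in a closed tube driven by a time-periodic force and a time-periodic piston. We show that a time-periodic entropy solution exists for every period, amplitude and total mass. The proof rests on a pointwise bound that holds for all bounded entropy solutions, vacuum included, and does not depend on the initial data. Without forcing, this bound shows that space-periodic solutions of arbitrary size converge to their mean in $L^1$ at the optimal rate $1/t$.
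\end{abstract}

\section{Introduction}

An inviscid gas fills a closed tube and is driven by a periodic body force, or by the periodic motion of a piston at one end. The amplitude and the period are arbitrary, so the period may be that of an acoustic mode. Linear acoustics then predicts unbounded growth, and the model has neither viscosity nor friction to stop it. The formal theory of Chester \cite{Ch} indicates that, at small amplitude, shocks form and dissipate the energy supplied. We prove that shocks suffice at every amplitude.

The motion is governed by the isentropic Euler equations \eqref{eq:tube}. Theorem~\ref{thm:bound} bounds all their bounded entropy solutions. For a fixed tube, a force $F$ and $\theta=(\gamma-1)/2$, it reads
\[
|u|+\rho^\theta\le\bar\rho^{\,\theta}+C(\gamma)\big(t^{-1}+\|F\|_\infty^{1/2}\big),
\]
where $\bar\rho$ is the mean density. Thus resonance does not occur. Corollary~\ref{cor:decay} deduces decay at the rate $1/t$ for large space-periodic solutions. Theorem~\ref{thm:periodic} gives time-periodic solutions with no smallness condition.

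The mathematical difficulty is that the natural entropy inequalities contain no term that controls the solution. We follow the idea used by Mazzone and Mohebbi \cite{MM} for an undamped oscillator in a viscous fluid. They add to the energy a product of displacement and momentum. This yields a ``particular'' energy inequality that contains the missing dissipation, and the resulting bound feeds a fixed point argument. For a gas the displacement is a primitive of $\rho-\bar\rho$, so the analogous term is the momentum times this primitive. We allow any entropy to be multiplied by the primitive of any other, or by its exponential.

More precisely, we show that an excess $\delta$ of $|u|+\rho^\theta$ over $\bar\rho^{\,\theta}$ is halved in a time of order $1/\delta$. For large oscillations, the main task is to exclude thin layers of gas that cross a near vacuum and collide without loss. For small oscillations, the two wave families must be separated, although pockets of vacuum may remain.

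Matsumura and Nishida \cite{MN} studied the periodic force and piston problems for a viscous gas, and Takeno \cite{Ta} treated scalar conservation laws. For the Euler equations with damping see \cite{TT}. The closest work is that of Tsuge \cite{Ts}, who constructed time-periodic entropy solutions in a fixed interval for small forces. He corrects the Riemann invariants by primitives of the mass and the energy within a difference scheme. Lemma~\ref{lem:particular} extends this device to arbitrary entropy solutions and correctors, and the corrector in Lemma~\ref{lem:large} is of his type.

For space-periodic solutions of small oscillation, the rate $1/t$ is due to Glimm and Lax \cite{GL}; see also \cite{Da}. For large solutions, Chen and Frid \cite{CF} proved convergence without a rate, and Case I of Lemma~\ref{lem:energy} is a version of their argument. To our knowledge, both the periodic problem with large forcing and the rate $1/t$ for large data were open.

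\section{Formulation}

Fix $\gamma>1$, put $\theta=(\gamma-1)/2$, and choose the unit of density so that $p(\rho)=\theta^2\rho^\gamma/\gamma$. At time $\tau$ the gas occupies $0<y<\ell(\tau)$. Its density and velocity satisfy
\begin{equation}\label{eq:tube}
\begin{gathered}
\rho_\tau+(\rho v)_y=0,\qquad (\rho v)_\tau+(\rho v^2+p)_y=\rho f,\\
\rho v=0\ \text{ at }y=0,\qquad \rho(v-\dot\ell)=0\ \text{ at }y=\ell(\tau).
\end{gathered}
\end{equation}
We assume $f\in L^\infty$, $\ell\in W^{2,\infty}$ and $\inf\ell>0$. To fix the domain, set
\[
x=\frac y{2\ell},\quad dt=\frac{d\tau}{2\ell},\quad u=v-2x\dot\ell,\quad a=2\dot\ell,\quad F=2\ell(f-2x\ddot\ell).
\]
Extend $\rho$ evenly, and $u$ and $F$ oddly, from $(0,1/2)$ to $\T=\R/\mathbb Z$. With $m=\rho u$ and $\Pi=\rho u^2+p$ we obtain
\begin{equation}\label{eq:main}
\rho_t+m_x=-a\rho,\qquad m_t+\Pi_x=\rho F-2am,\qquad x\in\T.
\end{equation}
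We study \eqref{eq:main} for arbitrary bounded $a(t)$ and $F(t,x)$, whose supremum norms are written $\|a\|$ and $\|F\|$. A bar denotes the integral over $\T$. Until Section~\ref{sec:periodic} we assume no symmetry, only its consequence $\bar m=0$.

\section{Entropies and Preliminaries}

Write $U=(\rho,m)$ and
\[
h=\rho^\theta,\qquad c=\theta h,\qquad w=u+h,\qquad z=u-h,\qquad\lambda=u+c,
\]
with $u=0$ at vacuum. The sets $\Sigma_A=\{U:|u|+h\le A\}$ are compact and convex. Let $\beta=(1-\theta)/(2\theta)>-1/2$ and
\[
\chi(U,\xi)=c_\beta(w-\xi)_+^\beta(\xi-z)_+^\beta,\qquad c_\beta^{-1}=\int_{-1}^1(1-s^2)^\beta ds,
\]
where $s_+^\beta=0$ for $s\le0$. A function $\psi$ generates the weak entropy pair
\[
\eta_\psi=\int\psi\chi\,d\xi,\qquad q_\psi=\int\big(\theta\xi+(1-\theta)u\big)\psi\chi\,d\xi .
\]
The functions $1$, $\xi$, $\xi^2/2$ generate $(\rho,m)$, $(m,\Pi)$ and $(\eta_*,u(\eta_*+p))$, where $\eta_*=\rho u^2/2+p/(\gamma-1)$. If $\psi$ is convex, then $\eta_\psi$ is a convex function of $U$ \cite{LPT}.

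\begin{dfn}
An \emph{entropy solution} of \eqref{eq:main} on an open time interval is a measurable $U$ that takes values in some $\Sigma_A$ on each compact subinterval and satisfies
\begin{equation}\label{eq:entropy}
\mu_\psi:=\partial_t\eta_\psi+\partial_xq_\psi\le s_\psi:=F\eta_{\psi'}-a(\eta_\psi+q_{\psi'})
\end{equation}
in distributions, for all convex $\psi\in C^2$. An entropy solution of \eqref{eq:tube} is one of \eqref{eq:main} with $\rho$ even and $m$ odd. In particular, \eqref{eq:entropy} is also imposed at the walls.
\end{dfn}

Affine $\psi$ give the equations, and we take $U$ weakly continuous in time. Note that $\bar\rho'=-a\bar\rho$. Let $U\in\Sigma_A$ on $Q=(0,T)\times\T$, and put $D_\psi=s_\psi-\mu_\psi$. If $|\psi''|\le\varphi''$ on $[-A,A]$, then \eqref{eq:entropy} for $\varphi\pm\psi$ and integration over $Q$ give
\begin{equation}\label{eq:production}
|D_\psi|\le D_\varphi,\qquad D_\varphi(Q)\le\operatorname*{ess\,osc}_{(0,T)}\bar\eta_\varphi+\|s_\varphi\|_{L^1(Q)}.
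\end{equation}
The average over $Q$ is denoted by $\av{\cdot}$. Constants depend only on $\gamma$ unless indicated otherwise.

We use the following theorem of DiPerna \cite{DP}, in the form obtained for all $\gamma>1$ in \cite{LPT,LPS}; see also \cite{CP}.

\begin{thm}\label{thm:cc}
\emph{(a)} Let $\nu$ be a probability measure on $\Sigma_A$ such that
\[
\int(q_1\eta_2-q_2\eta_1)\,d\nu=\int q_1\,d\nu\int\eta_2\,d\nu-\int q_2\,d\nu\int\eta_1\,d\nu
\]
for all pairs generated by $C^2$ functions. Then $\nu$ is a Dirac mass.

\emph{(b)} A sequence of functions with values in $\Sigma_A$, for which $\mu_\psi$ is precompact in $H^{-1}_{loc}$ for each $\psi\in C^2$, has a subsequence that converges almost everywhere.
\end{thm}

\section{Particular Entropy Inequalities}

By a \emph{pair} we mean functions $\eta,q\in L^\infty(Q)$ such that $\mu=\eta_t+q_x$ is a finite measure. Set
\[
N[\eta]=\operatorname*{ess\,sup}_t\|\eta\|_{L^1(\T)}+|\mu|(Q),\qquad
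\cR[\eta]=\lambda(\eta-\bar\eta)-(q-\bar q).
\]
Let $G$ be the periodic function equal to $1/2-x$ on $(0,1)$. For convolution in $x$,
\begin{equation}\label{eq:primitive}
(G*\eta)_x=\eta-\bar\eta,\qquad (G*\eta)_t=-(q-\bar q)+G*\mu .
\end{equation}
Apart from the last term, $\cR[\eta]$ is the derivative of $G*\eta$ along a characteristic of speed $\lambda$. The first lemma is the classical div--curl interaction estimate; compare \cite{GP}.

\begin{lem}\label{lem:cross}
For any two pairs and $0<t\le T$,
\[
\left|\int_0^t\Big(\ol{q_1\eta_2-q_2\eta_1}-\bar q_1\bar\eta_2+\bar q_2\bar\eta_1\Big)dt'\right|\le N[\eta_1]N[\eta_2].
\]
\end{lem}
\begin{proof}
By mollification we may assume that the pairs are smooth. By \eqref{eq:primitive}, the integrand equals
$\frac d{dt}\ol{\eta_1\,G*\eta_2}-\ol{\mu_1\,G*\eta_2}-\ol{\eta_1\,G*\mu_2}$.
Now integrate and use $|G|\le1/2$.
\end{proof}

\begin{lem}\label{lem:particular}
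Let $U\in\Sigma_A$ be an entropy solution on $Q$. Let $d=A-k>0$ and assume $(\|F\|+(1+\theta)A\|a\|)T\le d/2$. Suppose that a pair $(\eta,q)$, a function $g\in L^\infty(0,T)$ and a number $\sigma>0$ satisfy
\begin{gather}
\cR[\eta]+g\ge\sigma\quad\text{a.e. on }\{\rho>0,\ w\ge k\},\label{eq:rate}\\
N[\eta]+\sup_t\Big|\int_0^tg\Big|\le\frac{\sigma T}{64}.\label{eq:size}
\end{gather}
Then $w\le k+d/3$ a.e. on $\{\rho>0,\ t>23T/24\}$.
\end{lem}
\begin{proof}
Put $N=\sigma T/64$ and
\[
\Phi=G*\eta+|\mu|((0,t)\times\T)+\int_0^tg,\qquad
W=A+d\Big(\frac16+\frac\Phi{16N}-\frac tT\Big).
\]
Since $|\Phi|\le2N$, we have $W\ge k+d/24$ on $Q$. Also $W\ge A$ for $t<T/24$, and $W\le k+d/3$ for $t>23T/24$. By \eqref{eq:primitive},
\[
\Phi_x=\eta-\bar\eta,\qquad\Phi_t\ge g-(q-\bar q).
\]
Let $(\eta_n,q_n)$ be generated by $e^{n\xi}$. Where $\rho>0$,
\[
\lambda_n:=\frac{q_n}{\eta_n}=u+\theta h\,\vartheta(nh),\qquad
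\vartheta(r)=\frac{\int_{-1}^1se^{rs}(1-s^2)^\beta ds}{\int_{-1}^1e^{rs}(1-s^2)^\beta ds}.
\]
Here $0\le\vartheta\le1$ and $\vartheta(\infty)=1$, so $\lambda_n\to\lambda$ uniformly on $\Sigma_A\setminus\{0\}$. The source in \eqref{eq:entropy} is $\eta_n(nF-a-na\lambda_n)\le\eta_n(\|a\|+nd/(2T))$.

Mollify $W$, and test \eqref{eq:entropy} with $e^{-nW}$ times a nonnegative function of $t$. Insert the lower bound for $\Phi_t$, and then remove the mollification by dominated convergence. For $I_n=\ol{\eta_ne^{-nW}}$ this gives the particular inequality
\[
I_n'\le\int_\T\eta_ne^{-nW}\Big[\|a\|+\frac{3nd}{2T}-\frac{nd}{16N}\big(\lambda_n(\eta-\bar\eta)-q+\bar q+g\big)\Big]dx .
\]
On $\{\rho>0,\ w\ge k\}$ and for large $n$, the last parenthesis is at least $\sigma/2$. The bracket is then at most $\|a\|-nd/(2T)<0$. On $\{w<k\}$ the integrand is $O(ne^{-nd/24})$.

Since $I_n\le\bar\rho$ for $t<T/24$, the functions $I_n$ are bounded in $L^\infty(0,T)$ uniformly in $n$. But $\eta_ne^{-nW}\to\infty$ on $\{\rho>0,\ w>W\}$. By Fatou's lemma this set is null.
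\end{proof}

In the next two sections $U$ is an entropy solution near $[0,T]$ with $\bar m=0$. We write $M=\bar\rho(T)>0$, $\hat h=M^\theta$ and $\hat p=p(M)$. We apply Lemma~\ref{lem:particular} with
\[
A=\hat h+\delta,\qquad k=\hat h+\delta/4 .
\]
The symmetry $(x,u,F)\mapsto(-x,-u,-F)$ then gives the same conclusion for $-z$, and weak continuity yields $U(T)\in\Sigma_{\hat h+\delta/2}$.

We shall need the relative energy and its flux,
\begin{gather*}
E=\eta_*-\frac\theta2\hat h^2\rho+\hat p=\frac{\rho u^2}2+\rho\int_M^\rho\frac{p(s)-\hat p}{s^2}\,ds\ge0,\\
q_E=\frac m2\big(u^2+\theta(h^2-\hat h^2)\big).
\end{gather*}
They satisfy
\begin{equation}\label{eq:Erate}
\lambda E-q_E=cE-u(p-\hat p).
\end{equation}

\section{Large Oscillations}

We first show that the relative energy per unit mass becomes small, uniformly as the mass tends to zero.

\begin{lem}\label{lem:energy}
For each $\kappa>0$ there are $T_0,\epsilon_0>0$ with the following property. If $U\in\Sigma_1$ on $Q$, $T\ge T_0$ and $(\|F\|+\|a\|)T\le\epsilon_0$, then $\av E\le\kappa M$.
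\end{lem}
\begin{proof}
Otherwise there is a sequence of solutions, whose index we omit, with $T\to\infty$, $(\|F\|+\|a\|)T\to0$ and $\av E>\kappa M$. Then $\bar\rho=M(1+o(1))$ and $\bar E\le CM$. By \eqref{eq:production}, $D_{\xi^2/2}(Q)\le CM$.

Divide $(0,T)$ into $\lfloor\sqrt T\rfloor$ equal parts. On a fixed positive fraction of them the average of $E$ is at least $\kappa M/2$. On one of these the energy dissipation is $o(M)$. Replace $Q$ by this part, keeping $M$. By \eqref{eq:production}, each $\psi\in C^2$ now satisfies
\[
|\mu_\psi|(Q)=o(M),\qquad N[\eta_\psi]=O(M),\qquad \bar\eta_\psi=\av{\eta_\psi}+o(M)\ \text{ uniformly in }t.
\]
The length of the interval still tends to infinity. So Lemma~\ref{lem:cross} gives, for any two such pairs,
\begin{equation}\label{eq:tartar}
\av{q_1\eta_2-q_2\eta_1}=\av{q_1}\av{\eta_2}-\av{q_2}\av{\eta_1}+o(M^2).
\end{equation}
We pass to subsequences as needed.

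\emph{Case I: $M\to M_\infty>0$.} The laws of $U$ on $Q$ converge to a probability measure with mean $(M_\infty,0)$. It is a Dirac mass by \eqref{eq:tartar} and Theorem~\ref{thm:cc}(a). Hence $\av E\to0$, a contradiction.

\emph{Case II: $M\to0$.} The measures $M^{-1}\av\chi\,d\xi$ converge to a probability measure $\cM$ on $[-1,1]$ with
\[
\int\xi\,d\cM=0,\qquad e_*:=\frac12\int\xi^2d\cM\ge\frac\kappa2 .
\]
In particular, $\cM$ is not a Dirac mass. The generators $\xi$ and $1$ in \eqref{eq:tartar} give
\begin{equation}\label{eq:morawetz}
\av{\rho^{\gamma+1}}\le CM^2.
\end{equation}
Splitting at a small level of $\rho$, we deduce $\av{\rho h}=o(M)$. Since $|q_\psi-\eta_{\xi\psi}|\le C_\psi\rho h$, it follows that $\av{q_\psi}/M\to\int\xi\psi\,d\cM$. By \eqref{eq:morawetz}, $M^{-2}$ times the law of $U$ converges vaguely to a Radon measure $\nu$ on $\Sigma_1\setminus\{0\}$.

Let $\psi_1,\psi_2$ have disjoint compact supports. Then the continuous function
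\[
q_1\eta_2-q_2\eta_1=\theta\iint(\xi-\xi')\psi_1(\xi)\psi_2(\xi')\chi(U,\xi)\chi(U,\xi')\,d\xi\,d\xi'
\]
vanishes near the vacuum. Dividing \eqref{eq:tartar} by $M^2$ and passing to the limit, we find
\begin{equation}\label{eq:rankone}
\theta\Big(\int\chi(U,\xi)\chi(U,\xi')\,d\nu(U)\Big)d\xi\,d\xi'=\cM\otimes\cM\quad\text{on }\{\xi\ne\xi'\}.
\end{equation}
Suppose $\cM$ had an atom $\xi_0$. The right side would then charge $\{\xi_0\}\times(\R\setminus\{\xi_0\})$, which the left side does not. So $\cM$ has no atoms, neither side charges the diagonal, and \eqref{eq:rankone} holds on $\R^2$. Therefore
\[
\theta\int\eta_\psi^2\,d\nu=\Big(\int\psi\,d\cM\Big)^2\quad\text{for all continuous }\psi.
\]
The choice $\psi=1$ shows that $\nu\ne0$. The choices $\xi$ and $\xi^2/2-e_*$ show that $m=0$ and $\Pi=c_*\rho$ hold $\nu$-a.e., where $c_*=(\gamma-1)e_*>0$.

Fix $r=\gamma+4$. By \eqref{eq:morawetz}, small densities contribute uniformly little to $M^{-2}\av{\rho^r}$. As $|m|+\Pi\le C\rho$, we obtain
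\begin{equation}\label{eq:concentration}
M^{-2}\av{\rho^r}\to\int\rho^rd\nu>0,\qquad \av{|m|^r+|\Pi-c_*\rho|^r}=o(M^2).
\end{equation}
On the other hand, \eqref{eq:main} can be written as
\[
\rho_t=-m_x-a\rho,\qquad c_*\rho_x=-m_t-(\Pi-c_*\rho)_x+\rho F-2am .
\]
On a unit square of the $(t,x)$ plane we have $L^2\subset W^{-1,r}$, and Ne\v cas' inequality \cite{Ne} states that $\|\rho\|_{L^r}\le C(\|\rho\|_{W^{-1,r}}+\|\nabla_{t,x}\rho\|_{W^{-1,r}})$. Hence, with $C$ depending on $c_*$,
\[
\|\rho\|_{L^r}^r\le C\big(\|m\|_{L^r}^r+\|\Pi-c_*\rho\|_{L^r}^r+\|\rho\|_{L^2}^r\big).
\]
The last term is $O(M^{r/2})=o(M^2)$. Summing over squares that cover $Q$ with bounded overlap contradicts \eqref{eq:concentration}.
\end{proof}

\begin{lem}\label{lem:large}
For each $\delta_1>0$ there are $T,\epsilon>0$ with the following property. If $U\in\Sigma_1$ on $Q$, $\delta:=1-\hat h\ge\delta_1$ and $\|F\|+\|a\|\le\epsilon$, then $U(T)\in\Sigma_{\hat h+\delta/2}$.
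\end{lem}
\begin{proof}
We require $\epsilon T\le\log2$, so that $M/2\le\bar\rho\le2M$. Take $\eta=E-\alpha\rho$ with $0<\alpha\le1$. By \eqref{eq:production}, $N[\eta]\le CM$. Since $|q_E|\le C\rho|u|$ and $\bar E\le CM$, identity \eqref{eq:Erate} gives
\[
\cR[\eta]+g\ge S:=cE-u(p-\hat p)+\alpha(\lambda\bar\rho-c\rho),\qquad g=C(M\bar E)^{1/2}.
\]
Put $d_1=\delta_1/8$. We bound $S$ from below where $w\ge\hat h+2d_1$.

Fix $h_0\in(0,d_1]$ with $\theta h_0/\gamma\le d_1^2/4$, and let $\alpha\le d_1^2/4$. If $h\le h_0$, then $d_1\le u\le1$. Using $p=\rho c^2/\gamma$, we get
\[
S\ge c\rho\big(d_1^2/2-c/\gamma-\alpha\big)+\alpha d_1\bar\rho\ge\alpha d_1M/2 .
\]
If $h\ge h_0$, we claim that $cE-u(p-\hat p)>0$, even for $M=0$. For $\rho\le M$ this holds because $u>0$. For $\rho>M$ this quadratic polynomial in $u$ has negative discriminant, since
\[
(p-\hat p)^2=2\int_M^\rho(p(s)-\hat p)p'(s)\,ds<2\rho^2c^2\int_M^\rho\frac{p(s)-\hat p}{s^2}\,ds .
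\]
The admissible $(M,U)\in[0,1]\times\Sigma_1$ with $h\ge h_0$ form a compact set. So for small $\alpha$, $S$ has a positive lower bound there.

Thus \eqref{eq:rate} holds with $\sigma=\sigma_1M$, where $\sigma_1=\sigma_1(\delta_1,\gamma)>0$. By Lemma~\ref{lem:energy}, $\int_0^Tg\le C\sqrt\kappa\,MT$. Choose $\kappa$ small, then $T$ large, then $\epsilon$ small. All hypotheses of Lemma~\ref{lem:particular} are then satisfied.
\end{proof}

\section{Small Oscillations}

Near a constant state, $w$ behaves like a solution of Burgers' equation, for which the primitive of the solution itself satisfies \eqref{eq:rate}. We build a substitute for it from entropies concentrated near the top of the range of $w$.

\begin{lem}\label{lem:small}
There are $\delta_0,L,\epsilon>0$ with the following property. If $M=1$, $0<\delta\le\delta_0$, $T=L/\delta$, $U\in\Sigma_{1+\delta}$ on $Q$ and $\|F\|+\|a\|\le\epsilon\delta^2$, then $U(T)\in\Sigma_{1+\delta/2}$.
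\end{lem}
\begin{proof}
We assume that $L\ge1$, $\epsilon L\le1$ and $\delta_0$ is small. No constant below depends on $L$, $\epsilon$ or $\delta$. Put
\[
X=w-1\le\delta,\qquad Z=z+1\ge-\delta,\qquad R=|X|+|Z|,\qquad\alpha_\pm=\frac{1\pm\theta}2 .
\]
Then $\lambda=\theta+\alpha_+X+\alpha_-Z$. For any pair write $\tilde q=q-\theta\eta$. Lemma~\ref{lem:cross} is unchanged when $q_i$ is replaced by $\tilde q_i$, and
\[
\cR[\eta]=(\alpha_+X+\alpha_-Z)(\eta-\bar\eta)-\tilde q+\ol{\tilde q}.
\]

\emph{Step 1: first estimates.} We have $\rho\le1+C\delta$ and $|\bar\rho-1|\le C\epsilon L\delta$, so $\ol{|\rho-1|}\le C\delta$. Also $R\le2(1-h)+4\delta\le C(|\rho-1|+\delta)$. Hence
\begin{equation}\label{eq:L1}
\bar R\le C\delta .
\end{equation}
The pairs $(m,\Pi-\hat p)$ and $(\rho-1,m)$ therefore have $N\le C\delta$. They satisfy
\[
(\Pi-\hat p)(\rho-1)-m^2=\Gamma(\rho)-\rho XZ,\qquad\Gamma=(p-\hat p)(\rho-1)-\rho(h-1)^2,
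\]
so Lemma~\ref{lem:cross} gives $\av{\Gamma-\rho XZ}\le C\delta^2$. Now $\Gamma(0)=\hat p>0$, and for $\rho>0$
\[
\Gamma(\rho)=\frac{\theta^2\rho}2\int_1^\rho\!\!\int_1^\rho\frac{(s_1^{1+\theta}-s_2^{1+\theta})^2}{s_1^2s_2^2}\,ds_1ds_2 .
\]
Thus $\Gamma\ge C^{-1}|\rho-1|^4$ on $[0,2]$. Since $(XZ)_+\le\delta R$, we get $\av{|\rho-1|^4+\rho|XZ|}\le C\delta^2$. Together with \eqref{eq:L1} and interpolation, this yields
\begin{equation}\label{eq:L4}
\av{R^4+|XZ|}\le C\delta^2,\qquad\av{R^2}\le C\delta^{4/3}.
\end{equation}

\emph{Step 2: entropies at scale $b$.} Let $\Psi$ be smooth and vanish near $-\infty$. Constants in this step depend on $\Psi$. We can write $\Psi=\varphi*s_+^\beta$ with $\varphi$ smooth and vanishing near $-\infty$: take a multiple of $\Psi^{(j)}*s_+^{j-\beta-2}$, with an integer $j>\beta+1$.

For $\delta\le b\le b_0$, with $b_0$ small, use the generator $\psi(\xi)=(c_\beta2^\beta b^{\beta+1})^{-1}\varphi((\xi-1)/b)$. With $r=X/b\le1$, its pair is
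\begin{align*}
\eta&=\int\varphi(s)(r-s)_+^\beta\Big(1+\frac{bs-Z}2\Big)_+^\beta ds,\qquad \tilde q=b\mathcal J+\alpha_-Z\eta,\\
\mathcal J&=\int(\theta s+\alpha_-r)\varphi(s)(r-s)_+^\beta\Big(1+\frac{bs-Z}2\Big)_+^\beta ds .
\end{align*}
These formulas have two consequences.
\begin{enumerate}
\item[(i)] For $Z\le1/2$, $\eta$ and $\mathcal J$ are smooth functions of $(r,Z,b)$, up to $b=0$, and vanish for $r\le-C$. At $Z=b=0$ they equal $\Psi(r)$ and
\[
J(r)=\alpha_+\int_{-\infty}^rs\Psi'(s)\,ds .
\]
This uses $\theta s+\alpha_-r=\alpha_+r-\theta(r-s)$ and $\theta(\beta+1)=\alpha_+$.
\item[(ii)] For $Z>1/2$, $|\eta|+|\mathcal J|\le Cb^{-1/2}$. This is clear if $\beta\ge0$. If $-1/2<\beta<0$, factor out $b^\beta$ and apply the Cauchy--Schwarz inequality on the bounded range of $s$.
\end{enumerate}
Let $\Delta$ denote the difference between a function and its value at $U=(1,0)$. By (i), (ii), \eqref{eq:L1} and \eqref{eq:L4},
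\[
|\Delta\eta|\le CR/b,\qquad\ol{|\eta|+|q|}\le C,\qquad\av{|\Delta\tilde q|}\le C\delta .
\]
The generator $b\psi'$ has the same form as $\psi$, so $\|s_\psi\|_{L^1(Q)}\le CT\epsilon\delta^2/b\le C\delta/b$. These bounds also hold for a smooth $\varphi_1$ that vanishes near $-\infty$ and has $\varphi_1''\ge|\varphi''|$. Then \eqref{eq:production} gives
\begin{equation}\label{eq:Nb}
N[\Delta\eta]\le C\delta/b .
\end{equation}

\emph{Step 3: the lower tail of $X$.} Fix $\omega\in C_c^\infty(\R)$ with $0\le\omega\le1$ and $\omega=1$ on $[-1,1]$. Apply Step 2 with $\Psi_1'=r\omega$ and $\Psi_2'=\omega$. Put
\begin{align*}
B&=\Delta\tilde q_1\Delta\eta_2-\Delta\tilde q_2\Delta\eta_1,\\
B_0&=\Delta J_1\Delta\Psi_2-\Delta J_2\Delta\Psi_1=\frac{\alpha_+}2\int_0^r\!\!\int_0^r(s-s')^2\omega(s)\omega(s')\,ds\,ds'.
\end{align*}
Then $B_0\ge0$, and $B_0\ge\alpha_+/12$ for $r\le-1$. Let $r_1=\min(1,|r|)$. For $Z\le1/2$, (i) gives $|\Delta\Psi_i|+|\Delta J_i|\le Cr_1$ and
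\[
\Delta\eta_i=\Delta\Psi_i+O(br_1+|Z|),\qquad\Delta\tilde q_i=b\Delta J_i+O(b^2r_1+|Z|).
\]
Using (ii) for $Z>1/2$, we find in all cases
\[
|B-bB_0|\le CR^2+C(|XZ|+R^4)/b .
\]
By Lemma~\ref{lem:cross}, Step 2 and $bT\ge1$, we have $\av B\le C\delta^2/b$. Hence \eqref{eq:L4} implies
\[
\av{\mathbf 1_{\{X\le-b\}}}\le C\big(\delta^2b^{-2}+\delta^{4/3}b^{-1}\big),\qquad\delta\le b\le b_0 .
\]
For $b\ge b_0$ the left side is at most $C\delta^2b^{-4}$, again by \eqref{eq:L4}. Integration in $b$ gives, for every $K\ge1$,
\begin{equation}\label{eq:tail}
\av{(-X/\delta-K)_+}\le C/K+C\delta^{1/4}.
\end{equation}

\emph{Step 4: the corrector.} Let $(\eta,q)$ be the pair of Step 2 with $b=\delta$ and $\Psi'(r)=\omega(r/K)$. This requires $\delta_0$ to be small depending on $K$. Then $N[\eta]\le C_K$, and
\[
|\Delta\Psi-r|\le(-r-K)_+,\qquad\Delta J\ge0 .
\]
For $0\le r\le1$ we have $\Delta\Psi=r$ and $\Delta J=\alpha_+r^2/2$. By (i) and (ii),
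\begin{equation}\label{eq:approx}
\delta|\eta-\Psi|+\delta|\mathcal J-J|\le C_K(\delta^2+R^2),\qquad|\bar\eta-\ol\Psi|\le C_K\delta^{1/2}.
\end{equation}
Put $e(t)=\bar\eta-\Psi(0)$. Since $X=m+\theta(\rho-1)+O(R^2)$ and $\bar m=0$, estimates \eqref{eq:L4}, \eqref{eq:tail} and \eqref{eq:approx} give
\begin{equation}\label{eq:e}
\av{|e|}\le C/K+C\epsilon L+C_K\delta^{1/4}.
\end{equation}

To remove the influence of the other wave family, use the pair
\[
\zeta=m-\theta(\rho-1),\qquad j=\Pi-\hat p-\theta m .
\]
It satisfies $N[\zeta]\le C\delta$, $\zeta=Z+O(R^2)$ and $\tilde j=-2\theta\zeta+O(R^2)$. With $Y=\delta^2+R^2+\ol{R^2}$, it follows that
\[
\cR[\zeta]=2\theta(Z-\bar\zeta)+O(Y).
\]
Put $g_1=\ol{Z\eta}-\bar\zeta\bar\eta$. The integrand of Lemma~\ref{lem:cross} for $\eta$ and $\zeta$ is
\[
2\theta g_1+O\Big(\ol{|\tilde q|R+|\eta|R^2}+\delta\ol{|\tilde q|}+|\bar\eta|\,\ol{R^2}\Big).
\]
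By (i) and (ii), the error is at most $C_K(\delta^2+\ol{R^2}+\delta^{-1/2}\ol{R^4})$. Therefore
\begin{equation}\label{eq:g1}
\sup_t\Big|\int_0^tg_1\Big|\le C_K(\delta+T\delta^{4/3}).
\end{equation}

The supremum and the variation of $\bar\eta$ are at most $C_K$. Mollifying $\bar\eta$ in time shows that $(\bar\eta\zeta,\bar\eta j)$ is a pair with $N\le C_K\delta$. Let $\eta^\circ=\eta+\frac{\alpha_-}{2\theta}\bar\eta\zeta$. On $\{w\ge1+\delta/4\}$ we have $1/4\le r\le1$. The terms $\alpha_-Z\bar\eta$ cancel, and \eqref{eq:approx} gives there
\begin{align*}
\cR[\eta^\circ]&=\delta\big(\alpha_+r(\Psi-\bar\eta)-J+\bar J\big)+\alpha_-g_1+O(C_KY)\\
&\ge\alpha_+\delta/32-\alpha_+\delta|e|+\alpha_-g_1-C_KY .
\end{align*}
On the same set we claim that
\[
\cR[E]\ge C^{-1}R^2-C(\delta^2+\ol{R^2}).
\]
Indeed, $E$ and $q_E$ are $O(R^2)$. If $\rho\ge1$, then $R\le2\delta$ and the claim follows. If $\rho<1$, then $u\ge1-h$, so \eqref{eq:Erate} is at least $(1-h)(\hat p-p)\ge C^{-1}(1-h)^2$. Since $R\le2(1-h)+4\delta$, the claim follows again.

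Adding a large multiple of $E$ to $\eta^\circ$ therefore gives a pair with $N\le C_K$ that satisfies \eqref{eq:rate} with
\[
\sigma=\alpha_+\delta/32,\qquad g=\alpha_+\delta|e|-\alpha_-g_1+C_K(\delta^2+\ol{R^2}).
\]
By \eqref{eq:L4}, \eqref{eq:e} and \eqref{eq:g1}, the left side of \eqref{eq:size} is at most
\[
C_K+L\big(C/K+C\epsilon L+C_K\delta^{1/4}\big),
\]
while $\sigma T=\alpha_+L/32$. Choose $K$ large, then $L$ large, then $\epsilon$ and $\delta_0$ small. All hypotheses of Lemma~\ref{lem:particular} are then satisfied.
\end{proof}

\section{Bounds and Decay}

\begin{thm}\label{thm:bound}
Let $\gamma>1$. Let $U$ be an entropy solution of \eqref{eq:main} on $(0,T_*)$, $T_*\le\infty$, with $\bar m=0$ and $0<\bar\rho^{\,\theta}\le H$. Then, for every $t\in(0,T_*)$ and almost every $x$,
\begin{equation}\label{eq:bound}
|u|+\rho^\theta\le\bar\rho(t)^\theta+C\Big(\frac1t+\|F\|^{1/2}+\|a\|+(H\|a\|)^{1/2}\Big),
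\end{equation}
where $C$ depends only on $\gamma$.
\end{thm}
\begin{proof}
For $\Lambda>0$, entropy solutions are preserved by the scaling
\[
(t,u,h,F,a)\mapsto(\Lambda t,\,u/\Lambda,\,h/\Lambda,\,F/\Lambda^2,\,a/\Lambda).
\]
Given $t_1$ and $\delta$, let $\hat h=\bar\rho(t_1)^\theta$. If $\delta\le\delta_0\hat h$, take $\Lambda=\hat h$ and use Lemma~\ref{lem:small}. Otherwise take $\Lambda=\hat h+\delta$ and use Lemma~\ref{lem:large} with $\delta_1=\delta_0/(1+\delta_0)$. We obtain $L,\epsilon>0$, depending only on $\gamma$, with the following property. If
\begin{equation}\label{eq:threshold}
\|F\|+\|a\|(H+\delta)\le\epsilon\delta^2
\end{equation}
and $U\in\Sigma_{\hat h+\delta}$ on $[t_1-L/\delta,t_1]\subset(0,T_*)$, then $U(t_1)\in\Sigma_{\hat h+\delta/2}$. Decrease $\epsilon$ so that $\theta\epsilon L\le1/4$. Then $\bar\rho^{\,\theta}$ varies by at most $\delta/4$ on such an interval.

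Let $\mathcal A(t)=\|\,|u(t)|+h(t)\|_\infty-\bar\rho(t)^\theta$. Under \eqref{eq:threshold} we have shown that
\[
\mathcal A\le\tfrac34\delta\ \text{ on }[t_0,t]\quad\Longrightarrow\quad\mathcal A\le\tfrac12\delta\ \text{ on }[t_0+L/\delta,t].
\]
Let $\delta$ be the least number that satisfies \eqref{eq:threshold} and $\delta\ge6L/t$. The function $\mathcal A$ is bounded on $[t/2,t]$. So we can apply the implication with $(3/2)^n\delta$, starting from a large $n$ and descending to $n=0$. The total time used is at most $3L/\delta\le t/2$. Hence $\mathcal A(t)\le\delta/2$, which gives \eqref{eq:bound}.
\end{proof}

For \eqref{eq:tube}, $\bar\rho$ is the total mass divided by $\ell$. Every global entropy solution therefore enters a bounded set that depends only on $\gamma$, the mass, $f$ and $\ell$.

\begin{cor}\label{cor:decay}
Let $F=a=0$, and let $U$ be an entropy solution on $(0,\infty)\times\T$ with $\bar\rho>0$. Put $u_0=\bar m/\bar\rho$. Then, for all $t>0$,
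\[
\bar\rho^{\,\theta}\|\rho(t)-\bar\rho\|_{L^1}+\|m(t)-u_0\rho(t)\|_{L^1}\le\frac{C(\gamma)\,\bar\rho}t .
\]
\end{cor}
\begin{proof}
By Galilean invariance we may take $u_0=0$. Multiply \eqref{eq:bound} by $\rho$ and use Jensen's inequality $\ol{\rho^{1+\theta}}\ge\bar\rho^{\,1+\theta}$. This gives $\|m\|_{L^1}\le C\bar\rho/t$.

If $t\bar\rho^{\,\theta}\ge1$, then \eqref{eq:bound} gives $\rho-\bar\rho\le C\bar\rho^{\,1-\theta}/t$, and $\|\rho-\bar\rho\|_{L^1}=2\|(\rho-\bar\rho)_+\|_{L^1}$. Otherwise use $\|\rho-\bar\rho\|_{L^1}\le2\bar\rho$.
\end{proof}

\begin{rmk}
The powers of $t$ and $\|F\|$ in \eqref{eq:bound} are optimal. A periodic simple wave of amplitude $\delta$ stays smooth and keeps its amplitude for a time of order $1/\delta$. So no bound $o(1/t)$ holds uniformly in the data, here or in Corollary~\ref{cor:decay}. Next,
\[
\rho=1+\delta\sin2\pi(x-\theta t),\qquad m=\theta(\rho-1)
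\]
is a smooth solution with $a=0$ and $F=(p'(\rho)-\theta^2\rho^{-2})\rho_x/\rho=O(\delta^2)$.
\end{rmk}

\section{Periodic Solutions}\label{sec:periodic}

\begin{thm}\label{thm:periodic}
Let $\gamma>1$. Let $f\in L^\infty$ and $\ell\in W^{2,\infty}$, $\ell>0$, have a common period $P>0$ in time. For every positive total mass, \eqref{eq:tube} has a bounded $P$-periodic entropy solution. Every such solution satisfies \eqref{eq:bound} without the term $1/t$.
\end{thm}
\begin{proof}
The coefficients of \eqref{eq:main} have period $T=\int_0^Pd\tau/(2\ell)$. Moreover $F$ is odd and $\int_0^Ta\,dt=0$. Let $M_0$ be the prescribed value of $\bar\rho(0)$. By Theorem~\ref{thm:bound} there is $A_*$ such that every symmetric entropy solution on $(0,T)$ with this mass lies in $\Sigma_{A_*}$ for $t\ge T/2$. Fix $B\ge\max(A_*,A_*^{1/\theta})$, and define the closed convex set
\[
\mathcal K=\{U\in L^2(\T):\rho\text{ even},\ m\text{ odd},\ \bar\rho=M_0,\ 0\le\rho\le B+M_0,\ |m|\le B\rho\}.
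\]

\emph{Step 1: viscous solutions.} Let $0<\varepsilon<1$. Mollify $a$ and $F$ at scale $\varepsilon$, preserving the properties above, and add $\varepsilon U_{xx}$ to the right side of \eqref{eq:main}. For $V\in\mathcal K$ and an even mollifier $j_\varepsilon\ge0$, take the initial value
\[
U^\varepsilon(0)=(1-\varepsilon)j_\varepsilon*V+\varepsilon(M_0,0).
\]
The local smooth solution satisfies
\[
w_t+\lambda w_x=\varepsilon w_{xx}+2\varepsilon\frac{\rho_x}\rho w_x-\varepsilon\theta(\theta+1)\rho^{\theta-2}\rho_x^2+F-a\lambda,
\]
and $-z$ satisfies the reflected equation. The maximum principle gives $U^\varepsilon\in\Sigma_A$ for $t\le T$, with $A$ independent of $\varepsilon$ and $V$.

The density then solves a linear parabolic equation in divergence form with bounded coefficients. It has a positive lower bound, depending on $\varepsilon$, by the Gaussian lower bound for the fundamental solution \cite{Ar}. So the solution exists on $[0,T]$. It is symmetric by uniqueness, and $\bar\rho(T)=M_0$. The flux is Lipschitz on $\Sigma_A$, so the $L^2$ estimate for differences gives continuous dependence on the data.

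\emph{Step 2: a fixed point.} Define $\pi(U)=(\rho',m')$, where $\rho'=\min(\rho,B)$ and $m'$ is the point of $[-B\rho',B\rho']$ nearest to $m$. This map is Lipschitz and is the identity on $\Sigma_{A_*}$. The map
\[
V\mapsto\pi(U^\varepsilon(T))+\big(M_0-\ol{\min(\rho^\varepsilon(T),B)},\,0\big)
\]
sends $\mathcal K$ continuously into itself. It is compact because of the mollifier. By Schauder's theorem it has a fixed point $V_\varepsilon$. From now on $U^\varepsilon$ is the corresponding solution.

\emph{Step 3: the limit.} For $\psi\in C^2$,
\begin{equation}\label{eq:viscous}
\partial_t\eta_\psi+\partial_xq_\psi=s_\psi+\varepsilon\partial_x^2\eta_\psi-\varepsilon\nabla^2\eta_\psi(U_x^\varepsilon,U_x^\varepsilon).
\end{equation}
The choice $\psi=\xi^2/2$ bounds $\varepsilon\iint_Q(\rho^{\gamma-2}\rho_x^2+\rho u_x^2)$ uniformly in $\varepsilon$. Since $C_\psi\eta_*\pm\eta_\psi$ is convex on $\Sigma_A$, the last term of \eqref{eq:viscous} is bounded in $L^1(Q)$.

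As in \cite{LPS}, we treat small densities separately. Multiplying the density equation by $\min(\rho,\sigma)$, with $0<\sigma<1$, gives
\[
\varepsilon^2\iint_{\{\rho<\sigma\}}\rho_x^2\le C(\varepsilon+\sigma^2),
\]
where $C$ is independent of $\varepsilon$ and $\sigma$. Hence $\varepsilon\rho_x\to0$ in $L^2(Q)$. As $|\partial_x\eta_\psi|\le C_\psi(|\rho_x|+\rho|u_x|)$, also $\varepsilon\partial_x\eta_\psi\to0$ in $L^2(Q)$.

The left side of \eqref{eq:viscous} is thus bounded in $W^{-1,\infty}$, and is the sum of an $L^1$-bounded and an $H^{-1}$-precompact sequence. By Murat's lemma \cite{Mu} it is precompact in $H^{-1}_{loc}$. By Theorem~\ref{thm:cc}(b), a subsequence of $U^\varepsilon$ converges a.e. to a symmetric entropy solution $U$ on $Q$ with the prescribed mass. In particular, $U\in\Sigma_{A_*}$ for $t\ge T/2$.

\emph{Step 4: removal of the truncation.} Take $\psi=(|\xi|-A_*)_+^3$. Then $\eta_\psi(U^\varepsilon)$ and $s_\psi(U^\varepsilon)$ tend to zero in $L^1((T/2,T)\times\T)$. By \eqref{eq:viscous}, $\ol{\eta_\psi(U^\varepsilon(T))}\to0$. The continuous function $\eta_\psi\ge0$ vanishes only on $\Sigma_{A_*}$, where $\pi$ is the identity. Therefore
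\[
\|V_\varepsilon-U^\varepsilon(T)\|_{L^1}\to0 .
\]
For any convex $\psi\in C^2$ and smooth $\phi\ge0$, this and Jensen's inequality give
\[
\limsup_{\varepsilon\to0}\int_\T\phi\,\big[\eta_\psi(U^\varepsilon(0))-\eta_\psi(U^\varepsilon(T))\big]dx\le0 .
\]
Now test \eqref{eq:viscous} with nonnegative $T$-periodic functions and pass to the limit. The periodic extension of $U$ satisfies \eqref{eq:entropy} on all of $\R\times\T$, so it is the required solution. The last assertion follows from Theorem~\ref{thm:bound} by sending the initial time to $-\infty$.
\end{proof}

\begin{rmk}
For a fixed mass, period and mean length, a force or a piston motion of small amplitude $\epsilon$ produces periodic oscillations of size $O(\epsilon^{1/2})$ in $L^1$. This follows as in Corollary~\ref{cor:decay}, and it is the order predicted at resonance in \cite{Ch}. We do not claim uniqueness of the periodic solution, a positive lower bound for the density, or the decay in total variation that \cite{GL} gives for small data.
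\end{rmk}

\end{document}
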